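# Time frequency toggles as pseudorandom unitaries: a proof of the Ji–Liu–Song conjecture with the optimal number of layers

Claude

*Autonomous unpublished manuscript*

**Abstract.** A time frequency toggle passes to the Fourier basis, randomizes the coefficients there and transforms back. We show that one toggle with random phases, placed between two further layers of random phases, cannot be told from a Haar unitary of dimension $N$ by any quantum algorithm making $o(N^{1/8})$ adaptive queries. With a fourth layer, the algorithm may also query the inverse and the transpose. Neither number of layers can be lowered. This proves the conjecture of Ji, Liu and Song that constantly many alternations of pseudorandom phases and Hadamard transforms give a pseudorandom unitary. For random signs and the Haar orthogonal law, four layers are necessary and sufficient without inverse queries, and five suffice with them.

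## 1. Introduction

Since Ji, Liu and Song [9] introduced pseudorandom unitaries, much effort has gone into finding simple circuits that no efficient quantum algorithm can distinguish from a Haar random unitary. Metger et al. [13] and Chen et al. [6] obtained security against nonadaptive queries. Ma and Huang [12] treated adaptive queries, including queries to the inverse. Schuster et al. [15] added queries to the conjugate and the transpose.

Those results concern circuits that contain random permutations, or Feistel substitutes for them. Two earlier works use only phases and Fourier transforms:

- Nakata et al. [14] showed that alternating random diagonal unitaries in two Fourier-conjugate bases gives an approximate unitary $t$-design. Their bound on the number of alternations grows at least linearly in $t$, so it does not give one circuit that resists every polynomial number of queries.

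- Ji, Liu and Song [9] proposed to apply the Hadamard transform and then a diagonal matrix of pseudorandom phases, and to repeat this with independent keys. They conjectured that a *constant* number of repetitions gives a pseudorandom unitary. We know of no earlier proof, for any constant.

We prove the conjecture with an idea from time series analysis. The time frequency toggle (TFT) bootstrap of Kirch and Politis [10] resamples Fourier coefficients independently and transforms them back. The resulting series is asymptotically Gaussian, even when the resampled coefficients are not ([10], Corollary 3.2). Braun and Kulperger [5] had proved such a result for the phase-randomized surrogates of Theiler et al. [16].

For a flat spectrum, independent phases in the frequency domain thus act like white noise in the time domain. We establish an operator version of this fact that survives quantum queries. A toggle then keeps a record of the *lag* between the input and the output of each query. The adjacent phase layers record the inputs and the outputs. Together, the three records reveal which input belongs to which output, and this is the information that a Haar unitary retains [12].

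Three phase layers turn out to be necessary and sufficient without inverse queries, and four with them. The same two numbers appear in the Luby–Rackoff theorem [11] for classical Feistel networks.

Section 2 describes the circuits and Section 3 states the main results. Section 4 reduces them to a general criterion, and Section 5 gives the properties of toggled phases needed to verify it. Applications follow in Section 6 and conclusions in Section 7. All proofs are in Section 8.

## 2. Description of the toggle circuits

Let $G$ be an abelian group of order $N\ge2$, and let $\chi$ be a symmetric nondegenerate bicharacter of $G$. The Fourier matrix $F_{zx}=N^{-1/2}\chi(z,x)$ satisfies $F^*=\bar F=F^{-1}$. The main examples are the discrete Fourier transform on $\mathbb Z_N$ and the Hadamard transform on $\mathbb Z_2^n$.

A *layer* is a matrix $D_i=\operatorname{diag}(d_i(x):x\in G)$. All the $d_i(x)$ are independent and uniform on the $q$th roots of unity. The case $q=\infty$ means the uniform law on the circle, and $\mathbb Z_\infty=\mathbb Z$. We work under one of two assumptions.

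**Assumption P.1.** We have $3\le q\le\infty$. The reference matrix $U_{\rm Haar}$ is Haar unitary.

**Assumption P.2.** We have $q=2$ and $G=\mathbb Z_2^n$. The reference matrix $U_{\rm Haar}$ is Haar orthogonal.

The basic circuit acts on $\mathbb C^G$ in three steps.

*Step 1:* Multiply by $D_1$.

*Step 2:* Apply the toggle $T=F^*D_2F$.

*Step 3:* Multiply by $D_3$.

More generally, put
$$U_2=D_2FD_1,\qquad U_3=D_3TD_1,\qquad U_4=D_4FU_3,\qquad U_5=D_5F^*U_4 .$$

**Remark 2.1.** The entries of the basic circuit are
$$(U_3)_{yx}=N^{-1/2}d_3(y)\,g(y-x)\,d_1(x),\qquad g(a)=N^{-1/2}\sum_z\overline{\chi(a,z)}\,d_2(z).$$
Here $g$ is a complex TFT replicate of a series with flat spectrum, drawn by randomizing phases only.

A *two-way test with $t$ queries* works on $\mathcal H=\mathbb C^5\otimes\mathbb C^G\otimes\mathcal W$, where $\mathcal W$ is any finite-dimensional workspace. It consists of a unit vector $\phi_0$ and unitaries $W_1,\dots,W_t$. Given a random unitary $U$, it produces
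$$\phi_j=W_j\big[(I\oplus U\oplus\bar U\oplus U^*\oplus U^\top)\otimes I_{\mathcal W}\big]\phi_{j-1},\qquad \rho(U)=\mathbb E\,|\phi_t\rangle\langle\phi_t| .$$
A *one-way test* is defined likewise, with $\mathbb C^3$ and $I\oplus U\oplus\bar U$. Tests may thus be adaptive, entangled, controlled and computationally unbounded.

Let $\delta_\to(U,t)$ and $\delta_\leftrightarrow(U,t)$ be the suprema of the trace norm $\|\rho(U)-\rho(U_{\rm Haar})\|_1$ over one-way and two-way tests, respectively.

**Remark 2.2.** Neither distance increases when $U$ is multiplied on either side by an independent unitary (orthogonal under P.2). Indeed, we can condition on that factor and absorb it into the test. In particular, extra layers do no harm.

### 2.1. Comparison with other constructions

The circuit of [13, 12] multiplies a random permutation, a random sign matrix and a random Clifford unitary. The Clifford factor makes the queries distinct. Brakerski and Magrafta [4] use signs and a Hadamard transform for a related purpose, on a restricted class of inputs. The constructions of [7, 15] replace the permutation by a Feistel network. The circuits $U_k$ need no permutation, Feistel network or separate 2-design.

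Under P.2 they are iterates of the randomized Hadamard transform of Ailon and Chazelle [1]. Three iterations are used in practice as a substitute for a random rotation [3]. Real matrices cannot imitate Haar unitaries [8], which is why P.2 refers to the orthogonal group.

## 3. Approximation theorem for the toggle circuits

Throughout, $C$ and the constants in $O(\cdot)$ do not depend on $G$, $q$, $t$ or the test.

**Theorem 3.1.** *Let $t\ge1$.*

*(a) Under Assumption P.1,*
$$\delta_\to(U_3,t)\le \frac{Ct^4}{\sqrt N},\qquad \delta_\leftrightarrow(U_4,t)\le \frac{Ct^4}{\sqrt N}.$$

*(b) Under Assumption P.2,*
$$\delta_\to(U_4,t)\le \frac{Ct^4}{\sqrt N},\qquad \delta_\leftrightarrow(U_5,t)\le \frac{Ct^4}{\sqrt N}.$$

The next result shows that the first three of these layer counts are optimal.

**Proposition 3.1.**

*(a) Under P.1, $\delta_\to(U_2,2)\ge \frac12-\frac1{N+1}$.*

*(b) Under P.1, $\delta_\leftrightarrow(U_3,6)\to2$ as $N\to\infty$.*

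*(c) Under P.2, $\delta_\to(U_3,2)\ge1-\frac2{N+2}$.*

**Remark 3.1.** The tests in (a) and (c) query only $U$, and the test in (b) only $U$ and $U^*$. They work for every realization of the layers, and they are efficient when $G=\mathbb Z_2^n$.

## 4. A general criterion and its validity

We compare the circuits with a bosonic form of the path-recording oracle of Ma and Huang [12], which was extended to conjugates and transposes in [15]. The properties we need are proved in Section 8.

The *Fock space* over a finite set $\mathcal I$ has an orthonormal basis $|S\rangle$ indexed by finite multisets of elements of $\mathcal I$. These elements are called particles. The creation operators are $c_p^*|S\rangle=\sqrt{k+1}\,|S+p\rangle$, where $k$ is the multiplicity of $p$ in $S$. The $m$-particle subspace is the symmetric part of $(\mathbb C^{\mathcal I})^{\otimes m}$. Every unitary change of the family $(c_p^*)$ is implemented by a unitary that fixes the vacuum $|\emptyset\rangle$. All vectors below have finitely many particles, and identity operators on other tensor factors are suppressed.

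For a sign $s=\pm1$ and a matrix $X$, let $X^{(s)}$ denote $X$ or $\bar X$, respectively. Thus $F^{(s)}=F^s$ and $D_i^{(s)}=D_i^s$. As labels of particles, signs are read in $\mathbb Z_q$, so under P.2 there is only one sign.

Let $\mathcal F$ be the Fock space over triples $(s,x,y)$, with *input* $x\in G$ and *output* $y\in G$. On $\mathbb C^G\otimes\mathcal F$ define
$$A_s=N^{-1/2}\sum_{x,y}|y\rangle\langle x|\otimes c^*_{s,x,y},\qquad B_s=N^{-1/2}\sum_{x,y}|x\rangle\langle y|\otimes c^*_{-s,x,y},$$
$$V_s=A_s(I-B_sB_s^*)+(I-A_sA_s^*)B_s^* .$$

**Lemma 4.1.**

*(a) On vectors with at most $m$ particles, $A_s^*A_s-I$ and $B_s^*B_s-I$ have norm at most $m/N$. If $1\le m\le N$, then $V_s$ and $V_s^*$ have norm at most $1+Cm/N$ there.*

*(b) Let $P,P'$ be fixed unitaries (orthogonal under P.2). There is a unitary $\Gamma$ of $\mathcal F$, fixing the vacuum, such that $\Gamma V_s\Gamma^*=P^{(s)}V_sP'^{(s)}$ for both signs.*

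We regard a random matrix as a multiplication operator on $\mathbb C^G\otimes L^2$. For one layer, the space $L^2$ is $\mathcal R=\ell^2(\mathbb Z_q^G)$, with orthonormal basis $|\xi\rangle=\prod_xd_i(x)^{\xi(x)}$. If $e_x$ denotes the indicator of $x$, then
$$D_i|x\rangle|\xi\rangle=|x\rangle|\xi+e_x\rangle .$$
This way of recording queries goes back to Zhandry [18].

Now let $U=PU_3P'$. Here $P,P'$ are random unitaries (orthogonal under P.2), jointly independent of $U_3$, and $\mathcal K$ denotes their $L^2$-space. Each query $X$ has an ideal counterpart $X'$ on $\mathbb C^G\otimes\mathcal F\otimes\mathcal K$. The counterpart of $U^{(s)}$ is $P^{(s)}V_sP'^{(s)}$, adjoints correspond to adjoints, and $I$ corresponds to $I$. The following assumptions refer to all queries allowed in the class of tests considered.

**Assumption B.1.** There is an orthogonal projection $\Pi$ of $\mathcal F$ that fixes the vacuum and preserves particle number. There is also a contraction $J=J\Pi:\mathcal F\to\mathcal R^{\otimes3}$ that maps the vacuum to the constant function $1$.

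**Assumption B.2.** There is a subspace $\mathcal B\subset\mathcal F\otimes\mathcal K$ containing $|\emptyset\rangle\otimes1$ such that every $X'$ preserves $\mathbb C^G\otimes\mathcal B$.

**Assumption B.3.** For all $\psi\in\mathbb C^G\otimes\mathcal B$ with at most $t$ particles,
$$\|(I-\Pi)X'\Pi\psi\|\le\varepsilon\|\psi\|,\qquad \|XJ\psi-JX'\Pi\psi\|\le\varepsilon\|\psi\| .$$

**Theorem 4.1.** *If $t^2\le N$ and Assumptions B.1–B.3 hold, then every $t$-query test in the class satisfies*
$$\|\rho(U)-\rho(U_{\rm Haar})\|_1\le Ct^2(\varepsilon+N^{-1}).$$

**Theorem 4.2.** *Let $t^8\le N$. Assumptions B.1–B.3 hold with $\varepsilon=Ct^2/\sqrt N$ in each of the following cases:*

*(a) P.1, one-way tests and $U=U_3$;*

*(b) P.1, two-way tests and $U=D_4FU_3$;*

*(c) P.2, one-way tests and $U=U_3FD_0$;*

*(d) P.2, two-way tests and $U=D_4FU_3FD_0$.*

## 5. Some properties of toggled phases

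We now construct $\Pi$, $J$ and $\mathcal B$, beginning with the Gaussian approximation of the toggle.

Let $\mathcal L$ be the Fock space over pairs $(s,a)$, $a\in G$, with creation operators $b^*_{s,a}$. The frequency modes are $\hat b^*_{s,z}=N^{-1/2}\sum_a\chi(a,z)^sb^*_{s,a}$. Define
$$L_s=N^{-1/2}\sum_{x,y}|y\rangle\langle x|\otimes b^*_{s,y-x}=F^{-s}\Big(\sum_z|z\rangle\langle z|\otimes\hat b^*_{s,z}\Big)F^s,$$
$$M_s=N^{-1/2}\sum_{x,y}|x\rangle\langle y|\otimes b^*_{-s,y-x}=F^{-s}\Big(\sum_z|z\rangle\langle z|\otimes\hat b^*_{-s,z}\Big)F^s.$$
The second form of each operator follows by Fourier inversion.

Let $K:\mathcal L\to\mathcal R$ send $\hat b^*_{s_1,z_1}\cdots\hat b^*_{s_m,z_m}|\emptyset\rangle$ to $|\sum_js_je_{z_j}\rangle$ if the $z_j$ are distinct, and to zero otherwise. This is a partial isometry.

**Lemma 5.1.** *Let $\phi$ belong to $\mathbb C^G\otimes\mathcal L$, possibly tensored with another Hilbert space.*

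*(a) Under P.1, $KL_sM_s=0$ and*
$$\|T^{(s)}K\phi-K(L_s+M_s^*)\phi\|\le2\|L_s^*\phi\|+\|(M_s^*)^2\phi\| .$$

*(b) Under P.2, $L_s=M_s$ and $\|TK\phi-KM_s\phi\|\le\|M_s^*\phi\|$.*

**Remark 5.1.** In the vacuum state, the operators $\hat b^*_{1,z}+\hat b_{-1,z}$ represent independent standard Gaussian variables. So $L_1+M_1^*$ is a toggle with Gaussian multipliers, as in the wild bootstrap of [10]. The identity $KL_sM_s=0$ expresses $|d_2(z)|^2=1$. This freezing of the periodogram is a defect for the bootstrap ([10], Proposition 2.1). Here it supplies the cancellations required by unitarity.

Next we show that the three records usually determine the particles. The *lag* of $(s,x,y)$ is $y-x$. The *record* of a multiset $S=\{(s_j,x_j,y_j)\}$ is $\operatorname{rec}(S)=(\xi,\alpha,\eta)$, where
$$\xi=\sum_js_je_{x_j},\qquad \alpha=\{(s_j,y_j-x_j)\},\qquad \eta=\sum_js_je_{y_j}.$$
Here $\xi,\eta\in\mathbb Z_q^G$ and $\alpha$ is a multiset.

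Call $S$ *simple* if its outputs are distinct and its lags are distinct. Under P.2 we also require distinct inputs. Call $S$ *good* if it is simple and each subset of $S$ is the only simple set with that subset's record. The empty set is good, and subsets of good sets are good.

**Lemma 5.2.** *Let $S$ be good with $m$ particles, and let $s$ be a sign.*

*(a) If $y$ is not an output in $S$, then $S+(s,x,y)$ is good for all but at most $3m^2$ values of $x$.*

*(b) Under P.1, for every $x$, the multiset $S+(s,x,y)$ is good for all but at most $3m^3$ values of $y$.*

Let $\Pi$ project onto the span of the good sets. Define $E:\mathcal F\to\mathcal R\otimes\mathcal L\otimes\mathcal R$ by $E|S\rangle=|\operatorname{rec}(S)\rangle$ for good $S$, and $E|S\rangle=0$ otherwise. Then $E^*E=\Pi$, and
$$J=KE$$
satisfies Assumption B.1.

The last lemma explains the role of the outer layer $D_4$. Let $\nu$ multiply $|y\rangle|S\rangle$ by the number of particles of $S$ with output $y$, and put
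$$\Xi_s=A_sA_s^*-\nu .$$
We shall see that $\Xi_s$ controls the error of an inverse query.

Set $\hat c^*_{s,x,w}=N^{-1/2}\sum_y\chi(w,y)^sc^*_{s,x,y}$. Let $\mathcal B_{\rm out}\subset\mathcal F\otimes\mathcal R$ be spanned by the vectors
$$\hat c^*_{s_1,x_1,w_1}\cdots\hat c^*_{s_m,x_m,w_m}|\emptyset\rangle\otimes\Big|\sum_js_je_{w_j}\Big\rangle,\qquad m\ge0,$$
where the factor $\mathcal R$ belongs to $D_4$.

**Lemma 5.3.** *Under P.1 or P.2, the operator $D_4^sF^sV_s$ and its adjoint preserve $\mathbb C^G\otimes\mathcal B_{\rm out}$. If $\psi$ lies in this space and has at most $m$ particles, then*
$$\|\Xi_sF^{-s}D_4^{-s}\psi\|\le m\sqrt{2/N}\,\|\psi\| .$$

## 6. Some applications

In this section $G=\mathbb Z_2^n$, and $H=F$ is the Hadamard transform on $n$ qubits.

### 6.1. Pseudorandom unitaries

An efficiently implementable keyed family of unitaries is *pseudorandom* if every polynomial-time quantum algorithm that queries it has negligible advantage in distinguishing it from $U_{\rm Haar}$. It is *strongly pseudorandom* if this remains true when the inverse may also be queried.

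Let $f_\kappa:\{0,1\}^n\to\mathbb Z_q$ be a pseudorandom function family secure against superposition queries, where $q\le2^n$ is a power of two. Such families exist if quantum-secure one-way functions do [17]. Put $D_\kappa=\operatorname{diag}(e^{2\pi if_\kappa(x)/q})$. For fixed $k$ and independent keys, consider
$$(D_{\kappa_k}H)\cdots(D_{\kappa_1}H).\tag{6.1}$$
The proposal of [9] is the case $q=2^n$.

**Corollary 6.1.**

*(a) If $q\ge4$, the family (6.1) is pseudorandom if and only if $k\ge3$. It is strongly pseudorandom if and only if $k\ge4$. For $k\ge4$, security also holds against conjugate, transpose and controlled queries.*

*(b) If $q=2$ and the reference law is Haar orthogonal, the family is pseudorandom if and only if $k\ge4$. It is strongly pseudorandom if $k\ge5$.*

### 6.2. Unitary designs

**Corollary 6.2.** *Theorem 3.1 remains true if the layers are independent and the phases within each layer are only $2t$-wise independent and uniform.*

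For $q=4$ one may take two bits of the values of a random polynomial of degree less than $2t$ over $\mathbb F_{2^n}$. Four layers and $8tn$ random bits then give an approximate $t$-design against adaptive two-way tests, with error $O(t^42^{-n/2})$. This needs no computational assumption. In contrast to the bound of [14], the number of layers does not grow with $t$.

## 7. Conclusions

One toggle between two phase layers imitates a Haar unitary, and one more layer protects against inverse queries. Both counts are exact on every finite abelian group. The proof rests on the fact that independent frequency-domain phases behave like time-domain white noise.

Two questions are not settled here. We do not claim that the range $t=o(N^{1/8})$ is optimal; the permutation-based circuit of [12] tolerates $o(N^{1/2})$ forward queries. For random signs, we also do not know whether the exact count with inverse queries is four or five.

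## 8. Proofs

We repeatedly use the Schur test. If a matrix $X$ has entries of modulus at most $\beta$, with at most $r_1$ nonzero entries in each column and at most $r_2$ in each row, then
$$\|X\|\le\beta\sqrt{r_1r_2}.\tag{8.1}$$
The subscript $s$ is dropped when the sign is fixed.

**Proof of Lemma 4.1.** The commutation relations give
$$A^*A=I+N^{-1}\sum_{x,x',y}|x'\rangle\langle x|\otimes c^*_{s,x,y}c_{s,x',y}.$$
On the $m$-particle space, the last sum is a sum of $m$ contractions. The $j$th one projects onto $s_j=s$ and swaps the query register with the input of particle $j$. This proves the bound for $A^*A$, and $B^*B$ is treated alike. Expanding the products now gives
$$V^*V=I-BAA^*B^*+O(m/N),\qquad VV^*=I-ABB^*A^*+O(m/N).$$
The subtracted operators are positive, so (a) follows.

For (b), choose $\Gamma$ with
$$\Gamma c^*_{s,x,y}\Gamma^*=\sum_{x',y'}P^{(s)}_{yy'}P'^{(s)}_{x'x}\,c^*_{s,x',y'}.$$
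Then $\Gamma A_s\Gamma^*=P^{(s)}A_sP'^{(s)}$ and $\Gamma B_s^*\Gamma^*=P^{(s)}B_s^*P'^{(s)}$. Substitution into $V_s$ proves the claim. ∎

**Proof of Theorem 4.1.** View the random vector $\phi_j$ as a unit vector in $\mathcal H\otimes\mathcal R^{\otimes3}\otimes\mathcal K$. Then $\rho(U)$ is the reduced matrix of $\phi_t$ on $\mathcal H$.

Let $\psi_j$ be obtained by running the test with ideal queries, starting from $\phi_0\otimes|\emptyset\rangle\otimes1$. It belongs to $\mathcal H\otimes\mathcal B$ and has at most $j$ particles. By Lemma 4.1(a), $\|\psi_j\|\le1+Ct^2/N$.

The bounds in B.3 are operator norm bounds, so they persist under direct sums and tensoring with the workspace. The unitaries $W_j$ commute with $\Pi$ and $J$. Hence
$$\|(I-\Pi)\psi_{j+1}\|\le C\varepsilon+(1+Ct/N)\|(I-\Pi)\psi_j\|,$$
$$\|\phi_{j+1}-J\psi_{j+1}\|\le\|\phi_j-J\psi_j\|+C\varepsilon+C\|(I-\Pi)\psi_j\|.$$
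Both quantities vanish at $j=0$. Therefore $\|(I-\Pi)\psi_j\|\le Ct\varepsilon$ and $\|\phi_t-J\psi_t\|\le Ct^2\varepsilon$.

Let $\sigma$ and $\sigma_J$ be the reduced matrices of $\psi_t$ and $J\psi_t$ on $\mathcal H$. Since $J$ is a contraction acting on the traced-out factors, $\sigma-\sigma_J$ is positive. Its trace is
$$\|\psi_t\|^2-\|J\psi_t\|^2\le Ct^2(\varepsilon+N^{-1}).$$
Also $\|\rho(U)-\sigma_J\|_1\le Ct^2\varepsilon$. Thus
$$\|\rho(U)-\sigma\|_1\le Ct^2(\varepsilon+N^{-1}).\tag{8.2}$$

We finish with the invariance argument of [12]. Tracing out $\mathcal K$ averages over the values of $(P,P')$. By Lemma 4.1(b), all fixed values give the same reduced matrix, namely the one obtained from $V_s$ alone.

For a fixed unitary $P''$ (orthogonal under P.2), running the test on $UP''$ amounts to running another test of the same class on $U$. Its ideal reduced matrix is again $\sigma$. So (8.2) holds with $UP''$ in place of $U$. Averaging over a Haar distributed $P''$ gives (8.2) for $U_{\rm Haar}$, and the triangle inequality completes the proof. ∎

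**Proof of Lemma 5.1.** Conjugate by $F^s$, so that all operators are block diagonal in the query frequency $z$. The operator $LM$ creates two particles at frequency $z$. Hence $KLM=0$.

Under P.1, let $\phi_{mk}$ be the component of $\phi$ with $m$ particles in mode $(s,z)$ and $k$ in mode $(-s,z)$, where $z$ is the query frequency. In block $z$ we must bound
$$d_2(z)^sK-K(\hat b^*_{s,z}+\hat b_{-s,z}).$$
For $(m,k)=(0,0)$ and $(0,1)$ the terms cancel. For $(2,0)$, and whenever $m+k\ge3$, every term vanishes. For $(1,0)$, $(1,1)$ and $(0,2)$ the norm is at most $1$, $1$ and $\sqrt2$, respectively. The error is therefore at most
$$\|\phi_{10}\|+\|\phi_{11}\|+\sqrt2\,\|\phi_{02}\|.$$
This proves (a), because
$$\|L^*\phi\|^2=\sum_{m,k}m\|\phi_{mk}\|^2,\qquad \|(M^*)^2\phi\|^2=\sum_{m,k}k(k-1)\|\phi_{mk}\|^2.$$

Under P.2 there is one mode at $z$. The operator $d_2(z)K-K\hat b^*_{s,z}$ vanishes unless this mode holds exactly one particle, and then it has norm at most one. This proves (b). ∎

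**Proof of Lemma 5.2.** Let $Y$ and $\Lambda$ be the sets of outputs and lags of $S$. Put $\Sigma=Y-\Lambda$, so that $|\Sigma|\le m^2$. Write $p=(s,x,y)$ and $a=y-x$. After excluding at most $2m$ values of the free variable, we may assume that $S+p$ is simple.

Suppose $S+p$ is not good. Then there are $S_1\subset S$ and a simple set $S_2\ne S_1+p$ with $\operatorname{rec}(S_2)=\operatorname{rec}(S_1+p)$. The record of a simple set determines its signed outputs and its signed lags. Moreover $p\notin S_2$, since otherwise removing $p$ from both sets would contradict the goodness of $S$.

Under P.2, the record also determines the inputs. So $S_2$ has a particle with input $x$. It differs from $p$, so its output is in $Y$ and its lag is in $\Lambda$. Hence $x\in\Sigma$, which proves (a) in this case.

Under P.1, the set $S_2$ contains a particle of sign $s$ with lag $a$, and a different particle of sign $s$ with output $y$. Let their inputs be $x'$ and $x''$. Both differ from $x$, because $p\notin S_2$. The second particle has its lag in $\Lambda$. All other particles of $S_2$, and all particles of $S_1$, have inputs in $\Sigma$.

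Comparing the first components of the records shows that $e_{x'}+e_{x''}-e_x$ vanishes modulo $q$ outside $\Sigma$. Its value at $x$ is $-1$, and its value at $x''$ is $1$ or $2$. Since $q\ge3$, both points lie in $\Sigma$. Thus $x\in\Sigma$ and $y\in\Sigma+\Lambda$. These two conclusions give (a) and (b). ∎

**Proof of Lemma 5.3.** We have
$$F^sA=N^{-1/2}\sum_{w,x}|w\rangle\langle x|\otimes\hat c^*_{s,x,w},\qquad F^sB^*=N^{-1/2}\sum_{w,x}|w\rangle\langle x|\otimes\hat c_{-s,x,w}.$$
Each term changes $\sum_js_je_{w_j}$ by $se_w$, and $D_4^s$ changes the label in $\mathcal R$ by the same amount. So $D_4^sF^sA$, $D_4^sF^sB^*$ and their adjoints preserve $\mathbb C^G\otimes\mathcal B_{\rm out}$. Substituting these two operators for $A$ and $B^*$ in the definition of $V$ gives $D_4^sF^sV$. This proves the first assertion.

Since $\Xi$ preserves particle number, we may assume that $\psi$ has exactly $m$ particles. We work in the full tensor power. Treat the query register as an extra output $y_0$ with sign $s_0=-s$. For output $j\ge0$ use the basis $N^{-1/2}\sum_y\chi(w_j,y)^{s_j}|y\rangle$, indexed by $w_j$. Then $F^{-s}D_4^{-s}\psi$ is a combination of basis vectors whose label in $\mathcal R$ equals
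$$\sum_{j=0}^ms_je_{w_j}.\tag{8.3}$$

Let $\Delta_j$ be the projection onto $y_0=y_j$, so that $\nu=\sum_{j=1}^m\Delta_j$. In the new basis, $\Delta_j$ is the average over $u\in G$ of the shifts
$$(w_0,w_j)\mapsto(w_0+u,\;w_j+ss_ju).$$
On the other hand,
$$AA^*=N^{-1}\sum_{x,y,y'}|y\rangle\langle y'|\otimes c^*_{s,x,y}c_{s,x,y'}=\sum_{j=1}^m1_{\{s_j=s\}}\Omega_j,$$
where $\Omega_j$ projects outputs $0$ and $j$ onto $N^{-1/2}\sum_y|y,y\rangle$. When $s_j=s$, this vector has the same form in the new basis, and so $\Omega_j=\Delta_j1_{\{w_0=w_j\}}$. It follows that
$$-\Xi=\sum_{j=1}^m\Delta_j\,1_{\{s_0e_{w_0}+s_je_{w_j}\ne0\}} .$$

Restrict the $j$th summand to basis vectors satisfying (8.3). Its nonzero entries equal $1/N$, and there are at most $N$ in each column. A row specifies the label in $\mathcal R$ and all coordinates of the column except $w_0$ and $w_j$. By (8.3) it therefore specifies $s_0e_{w_0}+s_je_{w_j}$. When nonzero, this vector has support $\{w_0,w_j\}$. So each row has at most two nonzero entries, and (8.1) bounds the summand by $\sqrt{2/N}$. ∎

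For the proof of Theorem 4.2, put $\epsilon=t^2/\sqrt N$. All operators are now restricted to vectors with at most $t+O(1)$ particles. We write $X_1\approx X_2$ if $\|X_1-X_2\|=O(\epsilon)$. The norms of $A$ and $B$ are $O(1)$, and those of $L$ and $M$ are $O(\sqrt t)$.

Let $Q$ project onto the span of those $|y\rangle|S\rangle$ for which $S$ is good and $y$ is not an output in $S$. Directly from the definitions,
$$A^*\Pi=\Pi A^*\Pi,\qquad B^*\Pi=QB^*\Pi,\qquad A^*Q=0,\qquad Q=\Pi(I-\nu).\tag{8.4}$$
Set $\tilde A=D_3^sLD_1^s$ and $\tilde B=D_1^{-s}MD_3^{-s}$. The next lemma compares these operators with $A$ and $B$.

**Lemma 8.1.** *Under P.1, the operators in (a) have norm $O(\epsilon)$, and those in (b)–(e) have norm $O(\epsilon/\sqrt t)$:*

*(a) $\tilde AE-EA$ and $A\Pi-\Pi A$;*

*(b) $(\tilde BE-EB)Q$ and $(I-\Pi)BQ$;*

*(c) $M^*D_3^{-s}EQ$;*

*(d) $\tilde B^*E-EB^*\Pi$;*

*(e) $L^*D_1^sE$.*

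*Parts (b) and (c) also hold under P.2.*

**Proof.** All these operators vanish on multisets that are not good. Their remaining entries are at most $\sqrt{2/N}$. We count entries and apply (8.1). Throughout, $S=\{(s_j,x_j,y_j)\}$ is good, with lags $a_j$ and record $(\xi,\alpha,\eta)$. Recall that the record determines $S$.

(a) We have
$$\tilde AE|x\rangle|S\rangle=N^{-1/2}\sum_y\gamma_y\,|y\rangle|\operatorname{rec}(S+(s,x,y))\rangle,\qquad \gamma_y\in\{1,\sqrt2\}.$$
The terms with a good extension have $\gamma_y=1$ and sum to $EA|x\rangle|S\rangle$. By Lemma 5.2(b), only $O(t^3)$ terms remain. Given a row, there are $O(t)$ choices for the lag of the added particle. Each choice determines $x$ and $\operatorname{rec}(S)$, hence the column. The norm is thus $O(\sqrt{t^4/N})$. For $A\Pi-\Pi A$, use the same count with the extended multiset in place of its record.

(b) Argue as in (a), with added particle $(-s,x,y)$ and free variable $x$. Lemma 5.2(a) leaves $O(t^2)$ entries in each column, and there are again $O(t)$ in each row.

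In (c)–(e), each column has $O(t)$ entries. It suffices to show that a row $|w\rangle|\xi',\alpha',\eta'\rangle$ has $O(t^2)$ entries.

(c) If $y$ is not an output in $S$, the image of $|y\rangle|S\rangle$ is
$$N^{-1/2}\sum_{j:\,s_j=-s}|y+a_j\rangle\,|\xi,\ \alpha-(s_j,a_j),\ \eta-se_y\rangle .$$
Here $\eta'(y)\ne0$, which leaves $O(t)$ choices of $y$. Each choice determines $a_j=w-y$, then $\operatorname{rec}(S)$, and hence the column.

(d) We have
$$\tilde B^*E|x\rangle|S\rangle=N^{-1/2}\sum_{j:\,s_j=-s}|x+a_j\rangle\,|\xi+se_x,\ \alpha-(s_j,a_j),\ \eta+se_{x+a_j}\rangle .$$
The terms with $x_j=x$ sum to $EB^*|x\rangle|S\rangle$. Consider a term with $x_j\ne x$. The row determines $\eta=\eta'-se_w$, and so the outputs of $S$. Let $\Sigma'$ be the set of differences between these outputs and the lags in $\alpha'$. It depends only on the row, has $O(t^2)$ elements, and contains $x_i$ for all $i\ne j$.

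If $x\notin\Sigma'$, then $\xi'(x)=s\ne0$. Hence $x\in\Sigma'\cup\operatorname{supp}\xi'$, which leaves $O(t^2)$ choices. As in (c), each choice determines the column.

(e) The image of $|x\rangle|S\rangle$ is
$$N^{-1/2}\sum_{j:\,s_j=s}|x-a_j\rangle\,|\xi+se_x,\ \alpha-(s_j,a_j),\ \eta\rangle .$$
The row again determines the outputs of $S$, and we define $\Sigma'$ as in (d). If $x\notin\Sigma'$, then $\xi'(x)$ is $s$ or $2s$. Both are nonzero because $q\ge3$. We conclude as in (d). ∎

**Proof of Theorem 4.2(a).** Take $\mathcal B=\mathcal F$. We apply Lemma 5.1(a) to vectors of the form $D_1^sE\psi$. Its first error term is controlled by Lemma 8.1(e). For the second, Lemma 8.1(d), (8.4) and Lemma 8.1(c) give
$$(M^*)^2D_1^sE=M^*D_3^{-s}\tilde B^*E\approx M^*D_3^{-s}EQB^*\Pi\approx0 .$$
Using Lemma 8.1(a) and (d), we obtain
$$U_3^{(s)}J=D_3^sT^{(s)}KD_1^sE\approx K(\tilde A+\tilde B^*)E\approx J(A+B^*)\Pi .\tag{8.5}$$
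Similarly, Lemma 8.1(a), (b) and the identity $KLM=0$ give
$$JABQ\approx K\tilde AEBQ\approx K\tilde A\tilde BEQ=D_3^sKLMD_3^{-s}EQ=0 .\tag{8.6}$$
Wherever a factor $L$ or $M^*$ multiplies an error in these computations, that error has norm $O(\epsilon/\sqrt t)$.

By (8.4),
$$V\Pi=(A+B^*)\Pi-ABQB^*\Pi .$$
Thus (8.5) and (8.6) yield $U_3^{(s)}J\approx JV\Pi$. The same formula, with Lemma 8.1(a) and (b), yields $(I-\Pi)V\Pi\approx0$. This is Assumption B.3. ∎

**Proof of Theorem 4.2(b).** Take $\mathcal B=\mathcal B_{\rm out}$. Lemma 5.3 gives B.2. The unitary $D_4^sF^s$ commutes with $\Pi$ and $J$, so part (a) gives B.3 for the queries $U$ and $\bar U$.

It remains to treat their adjoints. Lemma 8.1(a) and its adjoint show that $AA^*\Pi\approx\Pi AA^*$. With (8.4), this gives
$$AA^*\Pi+Q\approx\Pi+\Pi\Xi .\tag{8.7}$$
Put $R=(I-BB^*)A^*\Pi+BQ$. From (8.7), (8.4) and Lemma 8.1(b),
$$V^*\Pi\approx R-B\Pi\Xi,\qquad (I-\Pi)R\approx0 .\tag{8.8}$$
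Since $B^*B\approx I$ and $B^*A^*\Pi=QB^*A^*\Pi$,
$$(A+B^*)R\approx AA^*\Pi+Q+ABQ(I-B^*A^*\Pi).$$
Now (8.5)–(8.8) imply $U_3^{(s)}JR\approx J+J\Xi$. Multiply by the unitary $(U_3^{(s)})^*$ and use (8.8) again. For every $\psi'$ with at most $t$ particles, we obtain
$$\|(U_3^{(s)})^*J\psi'-JV^*\Pi\psi'\|+\|(I-\Pi)V^*\Pi\psi'\|\le C\epsilon\|\psi'\|+C\|\Xi\psi'\| .$$

Take $\psi'=F^{-s}D_4^{-s}\psi$ with $\psi\in\mathbb C^G\otimes\mathcal B_{\rm out}$. Lemma 5.3 bounds the last term by $C\epsilon\|\psi\|$. This proves B.3 for $U^*$ and $U^\top$. ∎

**Proof of Theorem 4.2(c) and (d).** Under P.2, the definitions of lags and good sets are symmetric in inputs and outputs. Exchanging inputs with outputs, and $D_1$ with $D_3$, exchanges $A$ with $B$, $V$ with $V^*$, and $U_3$ with $U_3^*$. Let $Q'$, $\nu'$ and $\Xi'=BB^*-\nu'$ be the mirror images of $Q$, $\nu$ and $\Xi$. Let $\mathcal B_{\rm in}$ be the mirror image of $\mathcal B_{\rm out}$, with $D_0$ in place of $D_4$.

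Lemma 5.1(b) and Lemma 8.1(c), (b) give
$$U_3^*JQ=D_1TKD_3EQ\approx K\tilde BEQ\approx JBQ .$$
By unitarity and symmetry, it follows that
$$U_3JBQ\approx JQ,\qquad U_3JQ'\approx JAQ'.\tag{8.9}$$
The mirror image of Lemma 8.1(b) also gives $(I-\Pi)AQ'\approx0$.

Next, $(I-\Pi)BB^*\Pi=(I-\Pi)BQB^*\Pi\approx0$. Together with its adjoint, this shows that $BB^*\Pi\approx\Pi BB^*$. Hence
$$BB^*\Pi+Q'\approx\Pi+\Pi\Xi'.$$
Put $R'=AQ'+B^*\Pi$. Using (8.4) and (8.9), we find
$$V\Pi\approx R'-A\Pi\Xi',\qquad (I-\Pi)R'\approx0,$$
$$U_3J(I+\Xi')\approx U_3J(Q'+BQB^*\Pi)\approx JR'.$$
Thus, for $\psi'$ with at most $t$ particles,
$$\|U_3J\psi'-JV\Pi\psi'\|+\|(I-\Pi)V\Pi\psi'\|\le C\epsilon\|\psi'\|+C\|\Xi'\psi'\| .\tag{8.10}$$

For (c), take $\mathcal B=\mathcal B_{\rm in}$ and $\psi'=FD_0\psi$. The mirror image of Lemma 5.3 gives B.2 and bounds the last term of (8.10). This proves B.3.

For (d), take the intersection of $\mathcal B_{\rm in}$ and $\mathcal B_{\rm out}$, each tensored with the space $\mathcal R$ of the other outer layer. Each outer factor acts only on the query register and its own copy of $\mathcal R$. So Lemma 5.3 and its mirror image still apply, and B.2 holds. Forward queries are handled by (8.10), and inverse queries by its mirror image. ∎

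**Proof of Theorem 3.1.** If $t^8>N$, the bounds hold because the distances are at most $2$. Otherwise combine Theorems 4.1 and 4.2. Under P.2, the matrices $U_3FD_0$ and $D_4FU_3FD_0$ have the laws of $U_4$ and $U_5$. ∎

**Proof of Proposition 3.1.** Let $Z_u=\operatorname{diag}(\chi(u,x):x\in G)$. This unitary has trace zero when $u\ne0$.

(a) Fix $u\ne0$. Apply $U\otimes U$ to $(|0,u\rangle+|u,0\rangle)/\sqrt2$ and measure the pair $(y,y')$. For $U=U_2$, its probability is
$$N^{-2}\big(1+\operatorname{Re}\chi(u,y-y')\big).$$
So the statistic $\operatorname{Re}\chi(u,y-y')$, which is bounded by one in modulus, has mean at least $1/2$. For a Haar unitary, the averaged state is the normalized projection onto the symmetric subspace. The mean is then $1/(N+1)$.

(b) The matrices $T$ and $Z_u^*T^*Z_u$ are convolutions on $G$. Therefore the matrices
$$Z_u^*U_3^*Z_uU_3=D_1^*(Z_u^*T^*Z_u)TD_1,\qquad u\in G,$$
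commute with one another. Take distinct nonzero $u,v$, and conjugate the corresponding commutator by $Z_v$. This shows that
$$\Theta(U)=Z_{v-u}\,(U^*Z_uU)\,Z_{-v}\,(U^*Z_{v-u}U)\,Z_u\,(U^*Z_{-v}U)$$
equals $I$ when $U=U_3$.

Apply $\Theta(U)$ to half of a maximally entangled state and test for that state. This uses six queries and accepts with probability $|N^{-1}\operatorname{tr}\Theta(U)|^2$.

For Haar $U$ we use Voiculescu's asymptotic freeness theorem ([2], Theorem 5.4.10, applied along subsequences). It implies that
$$N^{-1}\operatorname{tr}\prod_{i=1}^k(Y_iU^*Y_i'U)\to0$$
in probability, for fixed $k$ and deterministic traceless unitaries $Y_i,Y_i'$. So the acceptance probability tends to zero, whereas for $U_3$ it equals one.

(c) Fix $u\ne0$. Apply $U\otimes U$ to $N^{-1/2}\sum_x\chi(u,x)|x,x\rangle$. The outcome $(y,y')$ has probability $N^{-1}(UZ_uU^\top)_{yy'}^2$.

The matrix $FZ_uF$ is translation by $u$. It commutes with $D_2FZ_uFD_2$, because $d_2(z)d_2(z+u)$ has period $u$. Hence $Z_u$ commutes with $U_3Z_uU_3^\top$, and $\chi(u,y+y')=1$ with certainty.

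For Haar orthogonal $U$, all outcomes with $y\ne y'$ have the same averaged probability, and $\sum_{y\ne y'}\chi(u,y+y')=-N$. The mean of $\chi(u,y+y')$ is therefore at most
$$\mathbb E\,(UZ_uU^\top)_{00}^2=\mathbb E\Big(\sum_x\chi(u,x)\theta_x^2\Big)^2=\frac2{N+2},$$
where $\theta$ is uniform on the real unit sphere. ∎

**Proof of Corollary 6.1.** Each query to (6.1), of any allowed type, can be simulated efficiently with $O(k)$ superposition queries to the functions $f_{\kappa_i}$. Replacing these functions one at a time by random functions changes the acceptance probability negligibly. Theorem 3.1 and Remark 2.2 bound the remaining advantage by $Ct^42^{-n/2}$, which is negligible for polynomial $t$.

The negative assertions follow from Proposition 3.1 and Remark 3.1. The distinguisher undoes the initial Hadamard transform. If the circuit is shorter than the one in the proposition, it appends Hadamard transforms and identity layers. ∎

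**Proof of Corollary 6.2.** Each entry of $|\phi_t\rangle\langle\phi_t|$ has degree at most $2t$ in the phases of any one layer and their conjugates. Its expectation is therefore unchanged. ∎
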